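\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{exa}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\g}{\mathfrak g}
\newcommand{\n}{\mathfrak n}
\newcommand{\cO}{\mathcal O}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\bC}{\mathbf C}
\newcommand{\bP}{\mathbf P}
\newcommand{\bA}{\mathbf A}
\newcommand{\tL}{\widetilde\Lambda}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\gr}{gr}

\begin{document}

\title{Universal non-normality of orbital varieties in $A_l$}
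\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Nilpotent orbit closures in type $A$ are normal by Kraft and Procesi \cite{KP1}, and \cite{KP2}, \cite{So} determine the normal ones in the other classical types. For the orbital varieties inside a nilpotent orbit, or equivalently for the irreducible components of Springer fibers, the question of normality in type $A$ has been answered only for special families, such as the orbits of square zero \cite{PS}. There the answer is positive.

We prove that in general the answer is negative, in every characteristic, and that the failure is universal: every projective scheme is a fiber of a small modification of a singularity that occurs on a component of a Springer fiber of $GL_n$. The same singularities occur on orbital varieties, on Mirkovi\'c--Vilonen cycles, and on conormal varieties of Schubert varieties. In particular, every finite scheme is a fiber of the normalization of a component, the normalization need not be Cohen--Macaulay, and Springer fibers need not be Frobenius split. We also find an orbital variety in $\mathfrak{sl}_{25}$ whose closure cannot be quantized, and we prove Murphy's law for intersections of components. The method is to place quiver Grassmannians over a slice to the Steinberg variety.
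\end{abstract}

\maketitle

\section{Some lemmas on flags}

Let $k$ be an algebraically closed field of arbitrary characteristic. Varieties are reduced but may be reducible, and \emph{component} means irreducible component. Fibers of morphisms and intersections of components are taken with their scheme structure.

Two pointed $k$-schemes of finite type are \emph{smoothly equivalent} if a third one maps smoothly to both, preserving base points. The singularity $(T,\tau)$ \emph{occurs on} $T'$ if it is smoothly equivalent to $(T',\tau')$ for some $\tau'$. Normalization commutes with smooth base change. Hence smooth equivalence preserves normality, the Cohen--Macaulay property and $F$-purity, both for a variety and for its normalization. It also preserves the fiber of the normalization and the codimension of the non-normal locus.

We call a morphism a \emph{fibration} if it is smooth and its nonempty fibers are irreducible. The components of the source of a fibration are the nonempty preimages of the components of its target.

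An endomorphism $e$ \emph{lowers} a flag $F$ if $eF_i\subset F_{i-1}$ for all $i$. Let $x\in\mathfrak{gl}_n$ be nilpotent, with orbit $\cO$ and Jordan type $\lambda$. The Springer fiber $\cB_x$ is the variety of complete flags lowered by $x$. The \emph{orbital varieties} of $\cO$ are the components of $\cO\cap\n$, where $\n$ is the space of strictly upper triangular matrices.

\begin{prop}\cite{Sp}\label{spal}
The variety $\cB_x$ has pure dimension $\sum_i\binom{\lambda_i^*}{2}$, where $\lambda^*$ is the dual partition. The orbital varieties of $\cO$ have dimension $\frac12\dim\cO$. They are in bijection with the components of $\cB_x$, and corresponding varieties have the same singularities up to smooth equivalence.
\end{prop}

The map $y\mapsto(t-y)\,k[[t]]^n$ of \cite{Lu} identifies $\cO\cap\n$ with the intersection, in the affine Grassmannian, of the orbit $\mathrm{Gr}^\lambda$ and the semi-infinite orbit through $t\,k[[t]]^n$. So every orbital variety is an open subset of a Mirkovi\'c--Vilonen cycle.

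Now let $H$ be a vector space of dimension $N$, and let $\mathbf f=(f_1,\dots,f_s)$ and $\mathbf g=(g_1,\dots,g_s)$ be compositions of $N$. Write $\cF_{\mathbf g}$ for the variety of flags $0=G_0\subset\dots\subset G_s=H$ with $\dim G_i/G_{i-1}=g_i$. Fix a flag $F$ of type $\mathbf f$, with stabilizer $P_F$, and set
$$\cZ=\{(e,G)\in\mathfrak{gl}(H)\times\cF_{\mathbf g}\ :\ e\text{ lowers both }F\text{ and }G\}.$$
This fiber of the Steinberg variety is the union of the conormal bundles to the finitely many $P_F$-orbits in $\cF_{\mathbf g}$. It therefore has pure dimension $\dim\cF_{\mathbf g}$. Its components, the closures of these bundles, are conormal varieties of Schubert varieties.

The first lemma moves singularities from $\cZ$, where $e$ varies, to a single Springer fiber. The use of lattices follows \cite{Lu} and \cite{MV}. For Schubert varieties themselves there is a result in the same spirit in \cite{LM}.

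\begin{lem}\label{lattice}
Let $\Lambda_1,\dots,\Lambda_j$ be components of $\cZ$ through a point $z=(e,G)$. Let $m\geq\dim H/eH$, and let $x\in\mathfrak{gl}_{sm}$ be nilpotent with $m$ Jordan blocks of size $s$. Then there are components $C_1,\dots,C_j$ of $\cB_x$ such that the singularity $(\Lambda_1\cap\dots\cap\Lambda_j,\,z)$ occurs on $C_1\cap\dots\cap C_j$.
\end{lem}

\begin{proof}
Put $L=k[t]^m$ and take $x$ to be multiplication by $t$ on $L/t^sL$. Let $\cP$ be the variety of chains of subspaces
$$t^sL=A_{-s}\subset\dots\subset A_0\subset\dots\subset A_s=L$$
in which $t$ maps each term into the preceding one, and
$$\dim A_i/A_{i-1}=f_i,\qquad \dim A_{-i+1}/A_{-i}=m-g_i\qquad(1\leq i\leq s).$$
Since $t^{s-i}A_{-i}\subset t^sL$, we can write $A_{-i}=t^iB_i$ with $B_i\subset L$. Then $B_0=A_0$ and $B_s=L$. The conditions on the lower half of the chain become
$$tB_i\subset B_{i-1}\subset B_i,\qquad\dim B_i/B_{i-1}=g_i.$$
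Thus a point of $\cP$ amounts to an $N$-dimensional quotient module $L/A_0$ with two flags, of types $\mathbf f$ and $\mathbf g$, both lowered by $t$.

Let $\cZ^\sharp\subset\cZ\times\Hom(k^m,H)$ be the open set of triples $(e',G',\iota)$ with $\iota(k^m)+e'H=H$. For such a triple $\iota$ extends to a surjection $L\to H$ of $k[t]$-modules, where $t$ acts on $H$ by $e'$. Pulling back $F$ and $G'$ gives a point of $\cP$. Conversely, the triple is recovered from that point together with an isomorphism $L/A_0\simeq H$ carrying the first flag to $F$. All these constructions take images and kernels of maps of constant rank, so $\cZ^\sharp\to\cP$ is a principal $P_F$-bundle. Therefore $\cP$ has pure dimension
$$\dim\cF_{\mathbf g}+mN-\dim P_F=mN-\tfrac12\sum f_i^2-\tfrac12\sum g_i^2.$$

Let $\cB'\subset\cB_x$ be the closed subvariety of complete flags that refine a point of $\cP$. It is a flag bundle over $\cP$, so it has pure dimension
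$$\dim\cP+\sum\binom{f_i}{2}+\sum\binom{m-g_i}{2}=s\binom m2=\dim\cB_x.$$
Hence $\cB'$ is a union of components of $\cB_x$. Both projections
$$\cZ\longleftarrow\cZ^\sharp\times_{\cP}\cB'\longrightarrow\cB'$$
are fibrations. The second is surjective, and the image of the first contains $z$ by the choice of $m$. So each $\Lambda_i$ has the same preimage as some component $C_i$ of $\cB'$. Intersections commute with taking preimages, and the lemma follows.
\end{proof}

Next we write down a slice in $\cZ$. It has the shape of the example of Kashiwara and Saito \cite{KS}; see also \cite{Wi}. Let
$$W=W_1\oplus\dots\oplus W_q,\qquad V=V_0\oplus\dots\oplus V_p,\qquad H=W\oplus V.$$
Let $F$ and $G$ be the flags obtained by adding the summands in the orders
$$F:\ W_1,\dots,W_q,V_0,\dots,V_p\qquad\text{and}\qquad G:\ W_q,\dots,W_1,V_p,\dots,V_0.$$
Thus $s=p+q+1$. Put $E=\Hom(W,V)$ and $E^*=\Hom(V,W)$, and write $\xi_{ba}:V_a\to W_b$ for the blocks of $\xi\in E^*$. For an endomorphism $y$ of $V$ or of $W$, let $y_0$ be its block diagonal part and $y_+$ its strictly upper block triangular part. Define $\cS\subset E\times E^*$ to be the variety of pairs $(X,\xi)$ with
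\begin{equation}\label{slice}
(X\xi)_0=0,\qquad(\xi X)_0=0,\qquad(X\xi)_+X+X(\xi X)_+=X\xi X.
\end{equation}

\begin{lem}\label{open}
There is an affine space $\Gamma$ such that $\Gamma\times\cS$ is isomorphic to an open subset of $\cZ$. The variety $\cS$ has pure dimension $\dim E$. At the point of $\cZ$ given by $(0,\xi)\in\cS$, the endomorphism $e$ is $\xi$, extended by zero on $W$.
\end{lem}

\begin{proof}
Let $\Gamma\subset P_F$ be the group of upper block unitriangular elements of $GL(W)\times GL(V)$, and put $n_X=\left(\begin{smallmatrix}1&0\\X&1\end{smallmatrix}\right)$. The products $y\,n_X$ with $y\in\Gamma$ and $X\in E$ form the unipotent radical of a parabolic subgroup opposite to the stabilizer of $G$. So $(y,X)\mapsto y\,n_XG$ is an open immersion $\Gamma\times E\to\cF_{\mathbf g}$. Since $\Gamma$ preserves $\cZ$, it remains to find the part of $\cZ$ over the flags $n_XG$.

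An element lowering $F$ has the form $e=\left(\begin{smallmatrix}A&\xi\\0&D\end{smallmatrix}\right)$ with $A=A_+$ and $D=D_+$. We have
$$n_X^{-1}e\,n_X=\begin{pmatrix}A+\xi X&\xi\\DX-XA-X\xi X&D-X\xi\end{pmatrix}.$$
This lowers $G$ if and only if its lower left corner vanishes and its two diagonal corners are strictly lower block triangular. Equivalently, $A=-(\xi X)_+$, $D=(X\xi)_+$, and \eqref{slice} holds. Finally, $\dim\cF_{\mathbf g}-\dim\Gamma=\dim E$.
\end{proof}

\section{A theorem for quiver Grassmannians (review)}

Reineke \cite{Re} showed that every projective variety is a quiver Grassmannian, and Hille \cite{Hi} showed that a Kronecker quiver is enough. We need the statement for schemes, with control of a line bundle, so we recall the proof.

\begin{thm}\label{reineke}
Let $Y\subset\bP^r$ be a nonempty closed subscheme. There are linear maps $\phi_0,\dots,\phi_r:W_1\to W_2$ such that $Y$ is isomorphic to the scheme of pairs of lines $K_1\subset W_1$, $K_2\subset W_2$ with $\phi_i(K_1)\subset K_2$ for all $i$. Under this isomorphism $\cO_Y(1)\simeq K_1^{-1}\otimes K_2$.
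\end{thm}

\begin{proof}
Let $A_j$ be the space of forms of degree $j$ in $x_0,\dots,x_r$. Choose $d\geq2$ such that $Y$ is cut out by a subspace $J\subset A_d$. Put $W_1=J^\perp\subset A_d^*$ and $W_2=A_{d-1}^*$, and define $(\phi_i\lambda)(f)=\lambda(x_if)$. Evaluation of forms embeds $Y$ as a closed subscheme of the scheme of pairs, with $K_1=\cO_Y(-d)$ and $K_2=\cO_Y(1-d)$.

Conversely, take a pair with values in a local ring, and let $\lambda$ and $\mu$ generate $K_1$ and $K_2$. Write $\phi_i\lambda=y_i\mu$. Since $\lambda$ takes a unit value on some monomial, some $y_i$ is a unit. After renumbering and rescaling $\mu$, we may assume $y_0=1$. For $f\in A_{d-2}$ we get
$$\mu(x_if)=\lambda(x_0x_if)=y_i\,\mu(x_0f).$$
It follows that $\mu$, and then $\lambda$, is evaluation at $y=(y_0,\dots,y_r)$ multiplied by $\mu(x_0^{d-1})$. This factor must be a unit. As $\lambda$ kills $J$, the point $y$ lies in $Y$.
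\end{proof}

\section{A theorem for conormal varieties}

\begin{thm}\label{model}
Let $Y\subset\bP^r$ be a nonempty closed subscheme and let $\ell\geq2$. For suitable $V$ and $W$, there are a component $\Lambda$ of $\cS$, an affine open subset $\Lambda'\subset\Lambda$, a point $z\in\Lambda'$, and a projective surjective morphism $\pi:\tL\to\Lambda'$ with these properties.
\begin{enumerate}
\item $\tL$ is an irreducible, normal, local complete intersection.
\item $\pi$ is an isomorphism over a smooth open subset $\Lambda^\circ\subset\Lambda'$, and the complement of $\pi^{-1}(\Lambda^\circ)$ in $\tL$ has codimension at least $\ell$.
\item The scheme $\pi^{-1}(z)$ is isomorphic to $Y$, and $\cO_Y(1)$ is the restriction of a line bundle $\cL$ on $\tL$.
\end{enumerate}
\end{thm}

\begin{proof}
The first two steps apply to arbitrary $V$ and $W$.

\medskip
{\bf Step 1.}
We construct a scheme $\Sigma$ that is projective over $\cS$.

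Let $\cG$ be the product of Grassmannians parametrizing pairs $u=(U,K)$ of graded subspaces
$$U=\bigoplus U_a\subset V,\qquad K=\bigoplus K_b\subset W,$$
where the dimensions of the $U_a$ and $K_b$ are fixed. Let $\cE$ be the vector bundle on $\cG$ with fiber $\cE_u=\Hom(U,W/K)$. Put $\gamma=\dim\cG$ and $c=\operatorname{rank}\cE$. The incidence variety
$$I=\{(u,\xi)\in\cG\times E^*\ :\ \xi(U)\subset K\}$$
is a vector bundle over $\cG$. It is smooth and irreducible, of dimension $\gamma+\dim E-c$. The projection $\rho:I\to E^*$ is projective, and its fiber $Y_\xi$ is a quiver Grassmannian.

A tangent vector to $\cG$ at $u$ is a pair of graded maps $\alpha:U\to V/U$ and $\beta:K\to W/K$. For $(u,\xi)\in I$, the Zariski tangent space of $Y_\xi$ at $u$ is the kernel of
$$\delta:T_u\cG\to\cE_u,\qquad\delta(\alpha,\beta)=\xi\alpha-\beta\xi.$$
Identify $\cE_u^*$ with the space of $X\in E$ such that $X(K)=0$ and $X(W)\subset U$. For such $X$, every block of $X\xi$ kills $U$ and has image in $U$. Likewise every block of $\xi X$ kills $K$ and has image in $K$. The transpose of $\delta$ is
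$$\delta^*(X)=\big((X\xi)_0,\,-(\xi X)_0\big).$$

Let $\Sigma$ be the zero scheme of $\delta^*$ in the total space of $\cE^*$ over $I$. It is defined by $\gamma$ equations in a smooth variety of dimension $\dim E+\gamma$. Hence each of its components has dimension at least $\dim E$. Consider the projective morphism
$$\pi:\Sigma\to E\times E^*,\qquad(u,\xi,X)\mapsto(X,\xi).$$
The description of the blocks above shows that $(X\xi)_+X$, $X(\xi X)_+$ and $X\xi X$ all vanish on $\Sigma$. So $\pi(\Sigma)\subset\cS$. Moreover, as schemes,
\begin{equation}\label{fiber}
\pi^{-1}(0,\xi)=Y_\xi.
\end{equation}

\medskip
{\bf Step 2.}
Suppose that $\Omega^\circ\subset E^*$ is open, that $I^\circ=\rho^{-1}(\Omega^\circ)$ is nonempty, and that $I^\circ\to\Omega^\circ$ is a closed immersion. We show that this singles out a component of $\cS$.

The map $\delta$ is injective at each point of $I^\circ$. So the part $\Sigma^\circ$ of $\Sigma$ over $I^\circ$ is a vector bundle of rank $c-\gamma$. In particular it is smooth and irreducible, of dimension $\dim E$. Since $\Sigma^\circ$ is closed in $I^\circ\times E$, the map $\pi$ embeds it as a closed subvariety of $E\times\Omega^\circ$. By Lemma \ref{open}, the closure $\Lambda$ of $\pi(\Sigma^\circ)$ is a component of $\cS$.

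\medskip
{\bf Step 3.}
We choose the data. Take $W_1$, $W_2$ and $\phi_0,\dots,\phi_r$ from Theorem \ref{reineke}, so that $q=2$. Put $p=r+1$, and let $V_a=W_1$ for $1\leq a\leq p$. Let $V_0$ have dimension $h\geq 1$, to be fixed in Step 4. We require $K_1,K_2,U_1,\dots,U_p$ to be lines, and $U_0=V_0$. Note that $\gamma$ does not depend on $h$.

Define $\xi^0\in E^*$ by
$$\xi^0_{1a}=\mathrm{id},\quad\xi^0_{2a}=\phi_{a-1}\quad(1\leq a\leq p),\qquad\xi^0_{10}=\xi^0_{20}=0.$$
On $Y_{\xi^0}$ we have $U_a=K_1$ for all $a\geq1$. The remaining conditions are those of Theorem \ref{reineke}, so $Y_{\xi^0}\simeq Y$.

Let $\Omega\subset E^*$ be the affine open set on which $\xi_{11},\dots,\xi_{1p}$ are invertible. It contains $\xi^0$. Let $\Omega^\circ\subset\Omega$ be the open set on which, in addition, $\xi_{10}\neq0$ and $\xi_{20}\neq0$. For a point of $I^\circ$ with values in any $k$-algebra, the map $\xi_{b0}:V_0\to K_b$ is surjective. Hence
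$$K_b=\operatorname{im}\xi_{b0},\qquad U_a=\xi_{1a}^{-1}(K_1)\quad(a\geq1).$$
So $I^\circ\to\Omega^\circ$ is a proper monomorphism, and therefore a closed immersion.

The bundle $\Hom(V_0,K_b)$ is a direct summand of rank $h$ of the vector bundle $I\to\cG$. Thus the locus $\xi_{b0}=0$ has codimension $h$ in $I$. It follows that
\begin{equation}\label{codim}
\dim\big(\rho^{-1}(\Omega)\setminus I^\circ\big)\leq\dim I-h.
\end{equation}
In particular $I^\circ$ is nonempty, and Step 2 produces a component $\Lambda$.

\medskip
{\bf Step 4.}
Take $h=\gamma+\ell$, and let $\tL$ be the open subscheme of $\Sigma$ on which $\xi\in\Omega$. The fibers of $\Sigma\to I$ have dimension at most $c$, so \eqref{codim} gives
$$\dim(\tL\setminus\Sigma^\circ)\leq\dim I-h+c=\dim E-\ell.$$
By Step 1, no component of $\tL$ lies in this subset. Hence $\tL$ is irreducible of dimension $\dim E$. This is the expected dimension, so $\tL$ is a local complete intersection. It is smooth in codimension one, and is therefore reduced and normal. This proves (1).

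Put $\Lambda'=\Lambda\cap(E\times\Omega)$ and $\Lambda^\circ=\Lambda\cap(E\times\Omega^\circ)$. The set $\pi(\tL)$ is closed in $E\times\Omega$ and has $\pi(\Sigma^\circ)$ as a dense subset, so it equals $\Lambda'$. Step 2 and the estimate above give (2). Finally, (3) holds for $z=(0,\xi^0)$ and $\cL=K_1^{-1}\otimes K_2$, by \eqref{fiber} and Step 3.
\end{proof}

The theorem is not economical in the rank. The next example adds one dimension to the example of \cite{KS}.

\begin{exa}\label{nine}
Take $V_0=k$ and $V_1=V_2=W_1=W_2=k^2$, so that $N=9$ and $s=5$. Let all the $U_a$ and $K_b$ be lines. Let $\Omega$ be the open set on which the four blocks $\xi_{ba}$ with $a\geq1$ are invertible and
$$\theta=\xi_{21}^{-1}\xi_{22}\,\xi_{12}^{-1}\xi_{11}$$
has distinct eigenvalues. As in Step 3, the conditions $\xi_{10}\neq0$ and $\xi_{20}\neq0$ define an open set $\Omega^\circ\subset\Omega$ to which Step 2 applies. Let $\Lambda$ be the resulting component and put $\Lambda'=\Lambda\cap(E\times\Omega)$.

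For $\xi\in\Omega$, a point of $Y_\xi$ is determined by $U_1$, which must be an eigenline of $\theta$. So $Y_\xi$ is a subscheme of two reduced points, and $\delta$ is injective on $\rho^{-1}(\Omega)$. The part of $\Sigma$ over $\Omega$ is therefore smooth and irreducible. It maps onto $\Lambda'$ by a finite, unramified, birational morphism, which must be the normalization.

Suppose that two distinct points $(U,K)$ and $(U',K')$ lie over $(X,\xi)$. Then $K_b\neq K_b'$ for both $b$. This forces $\xi_{b0}=0$, and also $X=0$ because $X$ kills $K+K'=W$. Conversely, these equations give two points in the fiber. So the non-normal locus of $\Lambda'$ is
$$X=0,\qquad\xi_{10}=\xi_{20}=0.$$
It has codimension $4$, and two smooth branches of $\Lambda'$ meet along it. By Lemma \ref{open}, this singularity occurs on a conormal variety for $GL_9$.

Now let $z=(0,\xi)$ be the point of this locus with $\xi_{11}=\xi_{12}=\xi_{21}=1$ and $\xi_{22}$ diagonal, with distinct entries different from $0$ and $1$. Then $\xi$ has rank $4$, so we may take $m=5$ in Lemma \ref{lattice}. Hence $(\Lambda',z)$ occurs on a component of the Springer fiber of Jordan type $(5^5)$ in $\mathfrak{sl}_{25}$.
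\end{exa}

\section{Main theorem}

Singular components of Springer fibers in type $A$ go back to Vargas \cite{Var} and Spaltenstein \cite{Sp}. Fresse and Melnikov \cite{FM} found the Jordan types for which they appear. Perrin and Smirnov \cite{PS} proved that the components are normal and Cohen--Macaulay when $x^2=0$. Bogdanova and Lee \cite{BL} recently proved normality for the conormal varieties attached to a class of permutations that they call good. Failures of normality are known in other types (see \cite{PS}, \cite{BP}), but we know of no earlier one in type $A$.

\begin{thm}\label{main}
Let $Y$ be a nonempty projective scheme over $k$ and let $\ell\geq2$. There are an irreducible variety $\Lambda'$, a point $z\in\Lambda'$, and a projective birational morphism $\pi:\tL\to\Lambda'$ such that $\tL$ is a normal local complete intersection, the exceptional locus of $\pi$ has codimension at least $\ell$ in $\tL$, and
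$$\pi^{-1}(z)\simeq Y.$$
The singularity $(\Lambda',z)$ occurs on each of the following, for general linear groups of suitable rank:
\begin{enumerate}
\item a component of a Springer fiber of rectangular Jordan type;
\item an orbital variety;
\item a Mirkovi\'c--Vilonen cycle;
\item the conormal variety of a Schubert variety.
\end{enumerate}
\end{thm}

\begin{proof}
Take $\pi$ and $z$ from Theorem \ref{model}. By Lemma \ref{open}, $\Gamma\times\Lambda'$ is an open subset of a component of $\cZ$, which gives (4). Lemma \ref{lattice} then gives (1). Proposition \ref{spal} and the paragraph after it give (2) and (3).
\end{proof}

We state the next corollary for Springer fibers. It holds for the other three families as well.

\begin{cor}\label{bad}
\hfill
\begin{enumerate}
\item Every nonempty finite $k$-scheme is a fiber of the normalization of some component of a Springer fiber of type $A$. There are components that are neither normal nor Cohen--Macaulay, and the number of branches at a point is unbounded.
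\item There is a component whose normalization is not Cohen--Macaulay. In characteristic zero, this normalization does not have rational singularities.
\item In every positive characteristic there is a component such that neither it nor its normalization is Frobenius split. The Springer fiber containing it is not Frobenius split either.
\end{enumerate}
\end{cor}

\begin{proof}
It is enough to examine $\Lambda'$ near $z$. We may shrink $\Lambda'$ to any affine neighborhood of $z$ without affecting Theorem \ref{model}.

(1) If $Y$ is finite, then after shrinking $\pi$ is finite, so it is the normalization. If $Y$ has length at least two, then $\Lambda'$ is not normal at $z$. Since $\Lambda'$ is smooth in codimension one, it is not Cohen--Macaulay at $z$ either.

For (2) and (3), let $Y$ be a smooth plane quartic and take $\ell=3$. Shrink $\Lambda'$ so that $\cL$ is ample and all fibers of $\pi$ have dimension at most one. Then $H^2$ vanishes for every coherent sheaf on $\tL$, so each restriction map $H^1(\tL,\cL^j)\to H^1(Y,\cO_Y(j))$ is surjective. As $\cO_Y(1)$ is the canonical bundle of $Y$,
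\begin{equation}\label{nonzero}
H^1(\tL,\cO)\neq0\qquad\text{and}\qquad H^1(\tL,\cL)\neq0.
\end{equation}
This remains true after further shrinking. Let $\Lambda^\nu$ be the normalization of $\Lambda'$. It has a single point over $z$, because $Y$ is connected. We regard $\Lambda^\circ$ as an open subset of both $\tL$ and $\Lambda^\nu$. In each, its complement has codimension at least three.

(2) Suppose that $\Lambda^\nu$ is Cohen--Macaulay at the point over $z$. After shrinking, it is Cohen--Macaulay everywhere, as is $\tL$. Removing a subset of codimension at least three from a Cohen--Macaulay variety does not change $H^1(\cO)$. So
$$H^1(\tL,\cO)=H^1(\Lambda^\circ,\cO)=H^1(\Lambda^\nu,\cO)=0,$$
since $\Lambda^\nu$ is affine. This contradicts \eqref{nonzero}. The second assertion follows because rational singularities are Cohen--Macaulay.

(3) Suppose that $\Lambda'$ is $F$-pure at $z$, or that $\Lambda^\nu$ is $F$-pure at the point over $z$. After shrinking, $\Lambda^\circ$ is Frobenius split. The splitting extends to the normal variety $\tL$. Hence $H^1(\tL,\cL)$ embeds in $H^1(\tL,\cL^j)$ whenever $j$ is a power of the characteristic. The latter group vanishes for large $j$, which contradicts \eqref{nonzero}. Finally, a splitting of a reducible variety induces a splitting of each component. These facts about splittings are in \cite[\S\S1.1--1.2]{BK}.
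\end{proof}

In the orbit method one hopes to quantize the closure of an orbital variety by a highest weight module with the same formal character, up to a shift. See Joseph \cite{Jo2}, and Joseph and Melnikov \cite{JM}, who do this for the hypersurface orbital varieties of $\mathfrak{sl}_n$. Williamson \cite{Wi} found a simple highest weight module in type $A$ with reducible associated variety. The next result rules out all highest weights at once.

\begin{cor}\label{quant}
Let $\g=\mathfrak{sl}_{25}(\bC)$, identified with its dual. There is an orbital variety $\cV$ such that no $U(\g)$-module $M$ has a good filtration with $\gr M\simeq\bC[\overline\cV]$. No highest weight module has the formal character of $\bC[\overline\cV]$, up to a shift.
\end{cor}

\begin{proof}
Let $\cV\subset\cO$ be an orbital variety on which the singularity of Example \ref{nine} occurs. Its non-normal locus has a component $D$ of codimension $4$, and the normalization is smooth over the generic point of $D$. Put $S=S\g$ and $R=\bC[\overline\cV]$, and let $R^\nu$ be the normalization of $R$. Let $\mathfrak p\subset S$ be the prime ideal of $D$, and let $d$ be the codimension of $\cV$ in $\g$.

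The regular local ring $S_{\mathfrak p}$ has dimension $d+4$. Over it, $R^\nu_{\mathfrak p}$ is a Cohen--Macaulay module of dimension $4$, and $(R^\nu/R)_{\mathfrak p}$ is nonzero of finite length. By the long exact sequence, $\Ext^j_S(R,S)_{\mathfrak p}$ vanishes unless $j=d$ or $j=d+3$. For $j=d+3$ it is nonzero of finite length.

Suppose that $\gr M\simeq R$. Lift a free resolution of $R$ to a filtered free resolution of $M$, and apply $\Hom_{U(\g)}(-,U(\g))$. The resulting spectral sequence of $S$-modules starts at $\Ext^j_S(R,S)$, and its differentials raise $j$ by one. It converges to $\gr\Ext^j_{U(\g)}(M,U(\g))$, taken for a good filtration. After localization at $\mathfrak p$, all differentials vanish. So $\overline D$ is a component of the support of $\gr\Ext^{d+3}_{U(\g)}(M,U(\g))$.

By Gabber's theorem \cite{Ga}, the ideal of any component of the associated variety of a finitely generated $U(\g)$-module is closed under the Poisson bracket. Hence $D$ is coisotropic in $\cO$, and $\dim D\geq\frac12\dim\cO$. This is impossible, since $\dim D=\frac12\dim\cO-4$.

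Now let $M$ be a highest weight module. The filtration generated by its highest weight vector has $\gr M=S/J$ for an ideal $J$. The components of the support of $S/J$ are closures of orbital varieties \cite{Jo1}. The leading terms of the characters of the coordinate rings of such closures, the Joseph polynomials, are linearly independent \cite{Jo1}, \cite{Ho}. So if $S/J$ and $R$ have the same character, then $\overline\cV$ lies in the support of $S/J$. Then $R$ is a quotient of $S/J$ with the same character, and $\gr M=R$. This was excluded above.
\end{proof}

For intersections of components, Murphy's law holds in the exact sense of Vakil \cite{Va}.

\begin{thm}\label{murphy}
Let $T$ be a scheme of finite type over $\mathbf Z$ and let $\tau\in T(k)$. Then the singularity $(T_k,\tau)$ occurs on an intersection of components of a Springer fiber of type $A$.
\end{thm}

\begin{proof}
We use Mn\"ev's theorem in its scheme-theoretic form \cite{La}, \cite{LV}. It implies that there are an integer $p$ and a family $\mathcal A$ of three-element subsets of $\{0,\dots,p\}$ such that $(T_k,\tau)$ occurs on the scheme of $3\times(p+1)$ matrices $\xi$ defined by
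\begin{equation}\label{minors}
\det\xi_A=0\qquad(A\in\mathcal A).
\end{equation}
Here $\xi_A$ is the submatrix formed by the columns in $A$.

Take $q=1$, $W=k^3$ and $V_a=k$ for $0\leq a\leq p$. For $A\in\mathcal A$, apply Steps 1 and 2 of Theorem \ref{model} with $U=\bigoplus_{a\in A}V_a$ and $\dim K=2$. The hypothesis of Step 2 holds on the open set where $\xi_A$ has rank at least two, since there $K=\xi(U)$. We obtain a component $\Lambda_A$ of $\cS$ whose image in $E^*$ has closure $\{\det\xi_A=0\}$.

Scaling $X$ makes $k[\Lambda_A]$ a graded domain, and the entries of $X$ generate its ideal of positive degree. The scheme $\Lambda_A\cap\{X=0\}$ is thus the spectrum of the part of degree zero. It is therefore the reduced hypersurface $\det\xi_A=0$. The subspace $\{0\}\times E^*$ is also a component of $\cS$, by Lemma \ref{open}. Its intersection with all the $\Lambda_A$ is the scheme \eqref{minors}. Now apply Lemmas \ref{open} and \ref{lattice}.
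\end{proof}

\begin{rmk}
Over $\bC$, Theorem \ref{murphy} is false for a single component, because orbital varieties are Lagrangian. For example, let $T\subset\bA^5$ be the cone over the rational normal quartic. If its vertex occurred on an orbital variety, then some $T\times\bA^j$ would be the tangent cone of a Lagrangian subvariety. It would then be isotropic in a symplectic vector space of dimension $4+2j$. Its linear span has dimension $5+j$ and would be orthogonal to $\bA^j$, which is impossible.
\end{rmk}

\begin{rmk}
Over $\bC$, the same singularities appear in the other classical types by induction. Let $x$ be nilpotent in a Levi subalgebra of a parabolic subalgebra $\mathfrak q$, and let $x'$ be a general element of $x$ plus the nilradical of $\mathfrak q$. By \cite{LS}, the Springer fibers of $x$ and $x'$ have the same dimension. So each component of the first is a component of the second.

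In Lemma \ref{lattice} we may take $m$ to be even. Induce the orbit $(s^m)$ from $GL_{sm}\times(GL_{m+2})^{b/2}$ to the even orthogonal group, with $b>0$ even. The result is a very even orbit with partition $(a^m,b^2)$, where $a=2s+b$. These are the orbits whose closures are proved normal in \cite{So}. All the singularities of Theorem \ref{main} occur on components of their Springer fibers.
\end{rmk}

We have not determined the smallest rank in which normality fails. Example \ref{nine} gives the upper bounds $GL_9$ for conormal varieties and $GL_{25}$ for Springer fibers.

\end{document}
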